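\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{keylemma}[theorem]{Key lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quest}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}^M}
\newcommand{\V}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}

\title{Congruences of one-cycles and the Chow group of thickened zero-cycles}
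\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a smooth projective scheme over an excellent henselian discrete valuation ring we determine the kernel of the restriction map from one-cycles to zero-cycles on the $n$-th thickening of the special fibre. It is generated by the differences of \'etale multisections which agree modulo $\pi^n$. The result is integral, holds for each $n$ and in all characteristics, and does not assume the Gersten conjecture. It proves a conjecture of Kerz, with the filtration proposed by L\"uders. We also treat regular models and coefficients in Milnor K-theory. The proof rests on an approximation lemma for residues of symbols.
\end{abstract}

\maketitle

\section{Introduction}

Fix an excellent henselian discrete valuation ring $A$, and write $\pi$ for a prime element, $k$ for the residue field and $K$ for the fraction field. For an $A$-scheme $T$ put $T_n:=T\otimes_AA/(\pi^n)$. Throughout, $X$ is a connected regular scheme, projective and flat over $A$ of relative dimension $d\geq 1$, and $\K_*$ denotes the improved Milnor K-sheaves of \cite{Ke10}. The Zariski cohomology group $H^d(X_1,\K_{d,X_n})$ serves as the Chow group of zero-cycles of the thickening $X_n$. If the Gersten conjecture holds for $\K_{d,X}$, then Bloch's formula gives a map
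$$res_{X_n}:\CH_1(X)\cong H^d(X,\K_{d,X})\to H^d(X_1,\K_{d,X_n}).$$
Under this hypothesis L\"uders \cite[Thm. 1.1]{Lu18} proved that $res_{X_n}$ is surjective when $X$ is smooth over $k[[\pi]]$ with $\mathrm{ch}(k)=0$, or over $W(k)$ with $k$ perfect and $\mathrm{ch}(k)>2$. In \cite{Lu19} he treated general $A$ by an idelic argument. We remove the hypothesis and determine the kernel.

\begin{theorem}[Theorem \ref{main}, Propositions \ref{smoothgen} and \ref{divisible}]\label{thmA}
Let $X$ be smooth over $A$ and let $n\geq1$. Let $F_n\subset\CH_1(X)$ be generated by the classes $[Z]-[Z']$, where $Z,Z'\subset X$ are closed subschemes, finite and \'etale over $A$, with $Z_n=Z'_n$.
\begin{enumerate}
\item The map $res_{X_n}$ exists without assuming the Gersten conjecture, and the sequence
$$0\to F_n\to \CH_1(X)\xrightarrow{res_{X_n}} H^d(X_1,\K_{d,X_n})\to 0$$
is exact.
\item $F_n$ is the sum of the groups $\phi_*\ker[\Pic(C)\to\Pic(C_n)]$, where $\phi:C\to X$ runs through the $A$-morphisms from smooth projective relative curves.
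\item If $A$ has mixed characteristic $(0,p)$ and $pA=\pi^eA$, then $pF_n=F_{n+e}$ for $n>e/(p-1)$.
\end{enumerate}
\end{theorem}

Kerz conjectured that $res_{X_n}$ has an inverse modulo a filtration $F_n$ for which, in mixed characteristic, the pro-group $(F_n/p^r)_n$ vanishes \cite[Conj. 6.3]{Lu18}. L\"uders proposed the groups in (2) as a candidate. Theorem \ref{thmA} proves the conjecture for this filtration.

The theorem extends to bad reduction and to coefficients in Milnor K-theory. For $j\geq0$ let $\CH_1(X,K_j)$ be the homology of
$$\bigoplus_{y\in X_{(2)}}K^M_{j+1}(k(y))\to\bigoplus_{y\in X_{(1)}}K^M_{j}(k(y))\to\bigoplus_{y\in X_{(0)}}K^M_{j-1}(k(y)),$$
where $X_{(i)}$ is the set of points whose closure has dimension $i$. Thus $\CH_1(X,K_0)=\CH_1(X)$. With $q=d+j$ there are natural maps
$$\CH_1(X,K_j)\xleftarrow{\ \rho\ }H^d(X,\K_{q,X})\xrightarrow{\ i_n^*\ }H^d(X_1,\K_{q,X_n}).$$

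\begin{definition}\label{marked}
Let $P$ be a projective $A$-scheme. A \emph{marked subscheme} $(Z,u)$ of $P$ is a closed subscheme $Z$, finite and flat over $A$, whose local rings are complete intersections, together with units $u_1,\dots,u_j\in\O(Z)^\times$. Its class is
$$[Z,u]:=\sum_{z\in Z_K}\length(\O_{Z,z})\,\{u_1(z),\dots,u_j(z)\}\in\CH_1(P,K_j).$$
We call $(Z,u)$ and $(Z',u')$ \emph{congruent} if $Z_n=Z'_n$ and $u_i=u_i'$ on $Z_n$ for all $i$. Let $F_n(P)$ be the subgroup generated by the differences $[Z,u]-[Z',u']$ of congruent pairs.
\end{definition}

\begin{theorem}[Theorem \ref{main}]\label{thmB}
For all $n\geq1$ and $j\geq0$ the map $i_n^*$ is surjective and $\rho(\ker i_n^*)=F_n(X)$. Suppose moreover that $X$ is smooth over $A$ or that $\rho$ is bijective. Then $i_n^*=res_{X_n}\circ\rho$ for a unique map $res_{X_n}$, which induces an isomorphism
$$\CH_1(X,K_j)/F_n(X)\cong H^d(X_1,\K_{d+j,X_n}).$$
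\end{theorem}

The Gersten conjecture implies that $\rho$ is bijective. By \cite{Ke09,Ke10} the isomorphism is therefore unconditional for every regular $X$ in equal characteristic. In mixed characteristic $res_{X_n}$ becomes bijective modulo $p^r$ as soon as $n>re+e/(p-1)$ (Corollary \ref{finitelevel}). This is a form, at an explicit finite level, of the pro-isomorphism predicted by Kerz, Esnault and Wittenberg \cite[Conj. 10.1]{KEW16}.

Earlier results on the kernel concern finite coefficients. Modulo an integer invertible in $k$, restriction to the special fibre is bijective by \cite{SS10,KEW16}; see \cite{Lu17} for $j>0$. Modulo $p^r$ and over finite residue fields, there are results in the limit over $n$ for $d=1$, $j=0$ \cite[Sec. 3]{Lu18} and for $d=2$, $j=1$ \cite{HL19}.

Our strategy is to construct the inverse of $res_{X_n}$ on the Gersten complex. The difficulty is that a horizontal subvariety of $X$ may have a reducible special fibre, so that its term in the complex does not belong to a single point of $X_1$. We divide the complex by the symbols having an entry congruent to $1$ modulo $\pi^n$ and by the local parts of their boundaries. Key lemma \ref{key} shows that the quotient is again a complex. It is a complex of flasque sheaves on $X_1$ and receives a map from $\K_{q,X_n}$. This bounds the kernel from above. In Section \ref{secmoving} we express the resulting classes by congruent pairs.

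\begin{remark}
Congruence of cycles modulo a power of the parameter is used in related settings by Green--Griffiths \cite{GG05} and Park--\"Unver \cite{PU18}. Our approximation of symbols follows the idelic methods of Kato--Saito \cite{KS86} and Kerz \cite{Ke11}, on which \cite{Lu19} also builds. Section \ref{secmoving} combines the descent on the degree of Bass--Tate \cite{BT73} with Bloch's idea of embedding a normalised cycle in a projective space over $X$ \cite[App.]{EW16}.
\end{remark}

\section{Milnor K-theory and some calculations}

From now on $n\geq1$ and $j\geq0$ are fixed. We write $K_r$ for Milnor K-groups. Cohomology is Zariski cohomology unless stated otherwise. Let $\mathcal K'_*$ be the naive Milnor K-sheaf, the tensor algebra on $\O^\times$ modulo the Steinberg relations. We use four standard facts.
\begin{enumerate}
\item[(K1)] The map $\mathcal K'_r\to\K_r$ is surjective, and it is bijective at points with infinite residue field. The sheaf $\K_2$ is Quillen's $\mathcal K_2$ \cite[Prop. 10, Thm. 13]{Ke10}. On a projective $A$-scheme the kernel of $\mathcal K'_r\to\K_r$ is concentrated at closed points, so the two sheaves have the same $H^i$ for $i\geq1$.
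\item[(K2)] For a proper ideal $I$ of a local ring $R$, the map of naive groups $K_r(R)\to K_r(R/I)$ is surjective. Its kernel is generated by the symbols with an entry in $1+I$.
\item[(K3)] If $1-yt$ is a unit, there is a Dennis--Stein symbol $\langle y,t\rangle$ in Quillen's $K_2$. It equals $\{1-yt,t\}$ if $t$ is a unit, and $\langle y,b\rangle+\langle y,c\rangle=\langle y,b+c-ybc\rangle$ \cite[III.5.11]{We13}. Taking $b=1$ we get
\begin{equation}\label{DS}
\{1-yt,t\}=\Big\{\frac{1-yt}{1-y},\frac{t-1}{1-y}\Big\}
\end{equation}
whenever $t$, $t-1$, $1-y$ and $1-yt$ are units.
\item[(K4)] If the stalks of an abelian sheaf on a noetherian scheme vanish at all points whose closure has dimension $>i$, then its cohomology vanishes in degrees $>i$.
\end{enumerate}

For a projective $A$-scheme $P$ put
$$M_i(P):=\bigoplus_{y\in P_{(i)}}K_{i+j-1}(k(y)).$$
Tame symbols and norms define a differential $\partial$, and the complex $M_*(P)$ is covariant in $P$; see \cite{Ka86}, \cite{Ro96} and \cite[Sec. 2.2]{Lu20}. By definition $\CH_1(P,K_j)=H_1(M_*(P))$. On $X$ we obtain a complex $\mathcal M$ of flasque sheaves, with $\mathcal M_{d+1-i}$ in cohomological degree $i$. The map $\rho$ is induced by the augmentation $\K_{q,X}\to\mathcal M$.

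Let $L\supset K$ be a field and let $\V$ be a finite nonempty set of inequivalent discrete valuations of $L$ with $v(\pi)>0$. Assume that $\V$ has one element or that all its residue fields are infinite. Put $\O_\V=\bigcap_{v\in\V}\O_v$. For $r\geq1$ define subgroups of $K_r(L)$ by
\begin{align*}
U_\V&:=\big\langle\{f,g_2,\dots,g_r\}\ \big|\ f\in1+\pi^n\O_\V,\ g_i\in\O_\V^\times\big\rangle,\\
W_\V&:=\big\langle\{f,g_2,\dots,g_r\}\ \big|\ f\in1+\pi^{n+1}\O_\V,\ g_i\in L^\times\big\rangle.
\end{align*}
For $r=0$ both are zero. We write $U_v$ and $W_v$ if $\V=\{v\}$.

\begin{lemma}\label{symbols}
Let $r\geq1$.
\begin{enumerate}
\item $W_\V\subset U_\V$.
\item The map $K_r(L)/W_\V\to\bigoplus_{v\in\V}K_r(L)/W_v$ is bijective and identifies $U_\V/W_\V$ with $\bigoplus_vU_v/W_v$.
\item If $L'/L$ is finite and $\V'$ consists of all extensions to $L'$ of the $v\in\V$, then the norm maps $W_{\V'}$ into $W_\V$.
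\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose generators $t_v$ of the maximal ideals of $\O_\V$ with $t_v-1\in\O_\V^\times$. For $v\neq w$ there is a unit $c$ such that $b=t_v+ct_w$ is a unit, and then $\{t_v/b,ct_w/b\}=0$. Also $\{t_v,t_v\}=\{t_v,-1\}$. Hence $K_{r-1}(L)$ is generated by symbols whose entries are units, except for at most one entry $t_v$. Any $f\in1+\pi^{n+1}\O_\V$ has the form $1-yt_v$ with $y\in\pi^n\O_\V$. Now apply \eqref{DS}.

(2) Write $x\sim_vx'$ if $x/x'\in1+\pi^{n+1}\O_v$. We first show:
\begin{equation}\label{orth}
\text{if $x\sim_w1$ for all $w\neq v$ and $y\sim_v1$, then $\{x,y\}\in W_\V$.}
\end{equation}
By weak approximation and bilinearity we may assume in addition that $x\in\pi^{n+1}\O_v$ and that $y\in\pi^{n+1}\O_w$ for all $w\neq v$. Then $x+y\in1+\pi^{n+1}\O_\V$. So modulo $W_\V$ we have $\{x,y\}\equiv\{x/(x+y),y/(x+y)\}=0$.

For $x\in L^\times$ choose $x^{(v)}$ with $x^{(v)}\sim_vx$ and $x^{(v)}\sim_w1$ for $w\neq v$. We claim that
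$$\lambda_v:K_r(L)/W_v\to K_r(L)/W_\V,\qquad\{x_1,\dots,x_r\}\mapsto\{x_1^{(v)},\dots,x_r^{(v)}\},$$
is well defined. Only the Steinberg relation needs proof. Given $x\neq0,1$, choose $z$ with $z\sim_vx$, $1-z\sim_v1-x$ and $z\in\pi^{n+1}\O_w$ for $w\neq v$. Then $1-z$ is a choice for $(1-x)^{(v)}$, and $\{x^{(v)},1-z\}\equiv\{z,1-z\}=0$ by \eqref{orth}.

The projection of $\lambda_v$ to $K_r(L)/W_w$ is the identity for $w=v$ and zero otherwise. By \eqref{orth} every $\alpha\in K_r(L)$ is congruent to $\sum_v\lambda_v(\alpha)$ modulo $W_\V$. Finally $\lambda_v$ maps $U_v$ into $U_\V$. This proves (2).

(3) By (2) we may assume that $\V=\{v\}$. Approximating the entries of symbols shows that $K_r(L)/W_v$ does not change when $L$ is completed. Norms are compatible with base change, so we may assume that $L$ is complete. Let $U^iK_r$ be generated by the symbols with an entry in $1+\m^i$, and let $\epsilon$ be the ramification index of $L'/L$. By a theorem of Kato (\cite[Prop. 2]{Ka83}, see also \cite{Mo12}), the norm maps $U^{i\epsilon}K_r(L')$ into $U^iK_r(L)$ for all $i\geq1$. Take $i=(n+1)v(\pi)$.
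\end{proof}

On a projective $A$-scheme $P$ we fix a very ample sheaf $\O(1)$. A \emph{form} of degree $m$ is a section $E$ of $\O(m)$, and $V(E)$ is its zero scheme. Near a subscheme finite over $A$ we trivialise $\O(1)$ and regard forms as functions. A set of negative dimension is empty.

\begin{lemma}\label{forms}
Let $\Delta\subset P$ be a closed subscheme which is finite over $A$.
\begin{enumerate}
\item Let $c_1,\dots,c_s\in\O(\Delta)$ and finitely many closed subsets $\Gamma\subset P_1$ be given. For all sufficiently divisible $m$ there are forms $E_i$ of degree $m$ with $E_i|_\Delta=c_i$ such that $(\Gamma\cap V(E_1,\dots,E_s))\setminus\Delta$ has dimension at most $\dim\Gamma-s$ for each $\Gamma$.
\item Let $\mathcal L$ be a line bundle for which $H^0(P,\mathcal L)\to H^0(\Delta,\mathcal L)$ is surjective. If $G\in H^0(P,\mathcal L)$ and $g'\in H^0(\Delta,\mathcal L)$ agree on $\Delta_n$, then there is a section $G'\equiv G\bmod\pi^n$ with $G'|_\Delta=g'$.
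\end{enumerate}
\end{lemma}

\begin{proof}
(1) On each irreducible component of each $\Gamma$ which is not contained in $\Delta$, choose a closed point outside $\Delta$. By Serre vanishing there are forms $E,H$ of the same degree which are nonzero at these points and restrict to $c_1$ and $1$ on $\Delta$. Replace $\Gamma$ by $\Gamma\cap V(EH)$ and continue with $c_2$. At the end, equalise the degrees by multiplying each $E$ by a power of the corresponding $H$.

(2) Write $g'-G|_\Delta=\pi^nh$ and lift $h$.
\end{proof}

\section{The restriction map and algebraization}

For smooth schemes the following surjectivity is due to L\"uders \cite{Lu18,Lu19}. We give a proof which covers bad reduction.

\begin{proposition}\label{surj}
Let $P$ be a Cohen--Macaulay scheme, projective and flat over $A$, with $P_1$ of pure dimension $d\geq0$. For $q\geq d$ the map $i_n^*:H^d(P,\mathcal K'_{q,P})\to H^d(P_1,\mathcal K'_{q,P_n})$ is surjective.
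\end{proposition}

\begin{proof}
We use induction on $d$. If $d=0$, then $P$ is a finite disjoint union of local schemes and (K2) applies. Let $d\geq1$. By (K1) we may replace $\mathcal K'_q$ by $\K_q$. Put
$$\mathcal R=\bigoplus_\eta i_{\eta*}K_q(\O_{P_n,\eta}),\qquad \mathcal Q=\mathrm{coker}(\K_{q,P_n}\to\mathcal R),$$
where $\eta$ runs through the generic points of $P_1$. The sheaf $\mathcal R$ is flasque, and the kernel of $\K_{q,P_n}\to\mathcal R$ vanishes at each $\eta$. By (K4) the connecting map is thus a surjection
$$\delta:H^{d-1}(P_1,\mathcal Q)\to H^d(P_1,\K_{q,P_n}).$$

\emph{Step 1: classes supported on divisors.} Let $D\subset P$ be an effective Cartier divisor which is flat over $A$. Let $f$ be a local equation and $\iota:P\setminus D\to P$ the inclusion. Multiplication by $\{f\}$ defines a map
$$\mathcal K'_{q-1,D}\to\mathcal Q_D:=\mathrm{coker}(\K_{q,P}\to\iota_*\iota^*\K_{q,P}).$$
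It is well defined by (K2), since $\{1-yf,f\}=\langle y,f\rangle$ extends across $D$. As $D$ contains no $\eta$, the sheaf $\iota_*\iota^*\K_{q,P}$ maps to $\mathcal R$, and $\mathcal Q_D$ maps to $\mathcal Q$. The composite $\mathcal K'_{q-1,D}\to\mathcal Q$ factors through $\mathcal K'_{q-1,D_n}$.

The kernel of $\K_{q,P}\to\iota_*\iota^*\K_{q,P}$ is supported on $D$, so its $H^{d+1}$ vanishes. Hence the boundary of any class in $H^{d-1}(P,\mathcal Q_D)$ lifts to $H^d(P,\K_{q,P})$. By the induction hypothesis for $D$, the image of $i_n^*$ therefore contains the image under $\delta$ of $H^{d-1}(D_1,\mathcal K'_{q-1,D_n})$. Let $\mathcal P\subset\mathcal Q$ be the image of $\bigoplus_D\mathcal K'_{q-1,D_n}$. By (K4) the image of $i_n^*$ contains $\delta H^{d-1}(P_1,\mathcal P)$.

Let $\zeta\in P_1$ have codimension one. By the Chinese remainder theorem, every non-zero-divisor of $\O_{P_n,\zeta}$ is, up to a unit, the germ of a form which vanishes at no $\eta$. Such a form defines a divisor $D$ as above. So $\mathcal P_\zeta$ contains every symbol with at most one entry outside $\O_{P_n,\zeta}^\times$.

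\emph{Step 2: moving symbols.} Put $\mathcal Q'=\mathcal Q/\mathcal P$ and $\mathcal S=\bigoplus_\xi i_{\xi*}\mathcal Q'_\xi$, where $\xi$ runs through the points of codimension one of $P_1$. We claim that $H^0(\mathcal R)\to H^0(\mathcal S)$ is surjective.

The group $\mathcal Q'_\xi$ is generated by symbols $\{g_1,\dots,g_q\}$ of non-zero-divisors of $\O_{P_n,\xi}$. Choose successively $g'_i\in\prod_\eta\O_{P_n,\eta}^\times$ such that $g'_i/g_i\in1+g_1\cdots g_q\m_\xi$, and such that $g_i'$ is a unit at each of the finitely many points $\zeta\neq\xi$ of codimension one at which an earlier $g'_l$ is not. Then $\{g'_1,\dots,g'_q\}$ vanishes in $\mathcal Q'_\zeta$ for $\zeta\neq\xi$. At $\xi$ it differs from $\{g_1,\dots,g_q\}$ by a sum of symbols $\pm\{u,t_2,\dots,t_q\}$ with $t_i\in\O_{P_n,\xi}$ and $u\in1+t_2\cdots t_q\m_\xi$. Applying \eqref{DS} once for each non-unit $t_i$ turns such a symbol into a symbol of units. This proves the claim.

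It follows that $\mathcal Q'\to\mathcal S$ is surjective. Its kernel vanishes in codimension $\leq1$, so $H^{d-1}(\mathcal Q')=H^{d-1}(\mathcal S)$. This group is zero for $d\geq2$ and a quotient of $H^0(\mathcal R)$ for $d=1$. In both cases $\delta H^{d-1}(\mathcal P)=\delta H^{d-1}(\mathcal Q)$.
\end{proof}

\begin{proposition}\label{resdefined}
If $X$ is smooth over $A$, then $\rho$ is surjective and $i_n^*(\ker\rho)=0$.
\end{proposition}

\begin{proof}
In equal characteristic $\rho$ is bijective by \cite{Ke09,Ke10}. In mixed characteristic $(0,p)$ we use three theorems.
\begin{enumerate}
\item[(a)] The complex $\mathcal M$ is a resolution of $\K_{q,X}/\mathcal N$, where $\mathcal N$ is the kernel of the augmentation \cite[Thm. 1.1]{Lu20}.
\item[(b)] On a smooth scheme over a complete discrete valuation ring of mixed characteristic, the Gersten sequence for $\K_q/p^r$ is exact in the Nisnevich topology \cite{LM21}.
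\item[(c)] The Milnor K-groups of a field of characteristic $p$ have no $p$-torsion \cite{Iz91}.
\end{enumerate}
The sheaf $\mathcal N$ is supported on $X_1$ by \cite{Ke09}, so $H^{d+1}(X,\mathcal N)=0$. By (a), $\rho$ is surjective and its kernel is the image of $H^d(X,\mathcal N)$. By (K4) it suffices to show that $\mathcal N_\eta\to K_q(\O_{X_n,\eta})$ is zero at the generic points $\eta$ of $X_1$.

Let $R$ be the henselian local ring of $X\otimes_A\hat A$ at $\eta$, so that $R/\pi^n=\O_{X_n,\eta}$. Let $\alpha\in\mathcal N_\eta$. By (b) its image in $K_q(R)$ has the form $p^n\alpha'$. The image of $\alpha$ in $K_q(k(\eta))$ is a specialisation of its image in $K_q(k(X))$, hence zero. By (c) the image of $\alpha'$ in $K_q(k(\eta))$ is zero too. So $\alpha'$ is a sum of symbols with an entry in $1+\pi R$. Since $(1+\pi R)^{p^n}\subset1+\pi^nR$, the element $p^n\alpha'$ vanishes in $K_q(R/\pi^n)$.
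\end{proof}

\section{Approximation of residues and the inverse map}

Let $P$ be a projective $A$-scheme. We call the points of $P_K$, and their closures, \emph{horizontal}. Write
$$M_{m+1}(P)=C_m(P)\oplus M_{m+1}(P_1),\qquad C_m(P)=\bigoplus_yK_{m+j}(k(y)),$$
where $y$ runs through the points of dimension $m$ of $P_K$. Let $\partial^h:C_{m+1}(P)\to C_m(P)$ be the horizontal component of $\partial$. Let $\Xi_m(P)$ be the set of points of dimension $m$ of $P_1$.

A \emph{normal model} is an integral normal scheme $Y$, projective and flat over $A$. Let $\V(Y)$ be the set of valuations of $k(Y)$ given by the generic points of $Y_1$. For $y$ as above put $\V(y)=\V(Y)$, where $Y$ is the normalisation of $\overline{\{y\}}$. Each $v\in\V(y)$ has its centre in $\Xi_m(P)$, and $\V(y,\xi)$ denotes the set of those with centre $\xi$. For $m\geq1$ these valuations have infinite residue fields. For $m=0$ the set $\V(y)$ has one element, because $A$ is henselian. Put
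$$U_m(P):=\sum_{\phi:Y\to P}\phi_*U_{\V(Y)},\qquad\bar C_m(P):=C_m(P)/U_m(P),$$
where $\phi$ runs through the finite morphisms from normal models of relative dimension $m$.

\begin{lemma}\label{grading}
There is a decomposition $\bar C_m(P)=\bigoplus_{\xi\in\Xi_m(P)}\bar C_\xi$ with the following properties.
\begin{enumerate}
\item Push-forward along a finite morphism $\phi$ maps $\bar C_\xi$ into $\bar C_{\phi(\xi)}$.
\item The $\xi$-component of $\alpha\in K_{m+j}(k(y))$ is zero if $\xi\notin\overline{\{y\}}$ or if $\alpha\in U_{\V(y,\xi)}$.
\item $\bar C_\xi$ is generated by elements $\alpha\in K_{m+j}(k(y))$ with $\xi\in\overline{\{y\}}$ and $\alpha\in W_v$ for all $v\in\V(y)\setminus\V(y,\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W_m(P)=\bigoplus_yW_{\V(y)}\subset U_m(P)$. Then
$$C_m(P)/W_m(P)=\bigoplus_{\xi}\ \bigoplus_{y:\ \xi\in\overline{\{y\}}}K_{m+j}(k(y))/W_{\V(y,\xi)}.$$
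This is Lemma \ref{symbols}(2) for $m\geq1$, and it is obvious for $m=0$. By Lemma \ref{symbols}(3), finite push-forward respects this grading. For a normal model $Y$ of relative dimension $m$ the subgroup $U_{\V(Y)}/W_{\V(Y)}$ is graded, again by Lemma \ref{symbols}(2). Hence $U_m(P)/W_m(P)$ is graded, and the quotient grading has the stated properties.
\end{proof}

Now let $Y$ be a normal model of relative dimension $m+1$. Put $L=k(Y)$, $\V=\V(Y)$ and $r=m+j$. For $\xi\in\Xi_m(Y)$ the local ring $(\O_\xi,\m_\xi)$ of $Y$ is normal of dimension two. Let $\V_\xi\subset\V$ correspond to the components of $Y_1$ through $\xi$. We call $a\in\O_\xi$ \emph{prime to $\pi$} if it is a unit of $\O_{\V_\xi}$. The ring $\O_{\V_\xi}$ is the localisation of $\O_\xi$ at these elements. Let
$$\sigma_\xi:K_{r+1}(L)\to\bar C_\xi\subset\bar C_m(Y)$$
be the $\xi$-component of $\partial^h$.

\begin{keylemma}\label{key}
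Assume that $r\geq1$. Let $B$ be the image of $\partial^h(U_\V)$ in $\bar C_m(Y)$. Then $\sigma_\xi(U_{\V_\xi})\subset B$ for every $\xi\in\Xi_m(Y)$.
\end{keylemma}

\begin{proof}
The letters $\xi,\zeta$ denote points of $\Xi_m(Y)$, and $z$ denotes a horizontal prime divisor of $Y$, with tame symbol $\partial_z$. ``Close at $\zeta$'' refers to the $\m_\zeta$-adic topology of $\O_\zeta$. An element of $\O_\V$ lies in $\O_\zeta$ for all but finitely many $\zeta$. We start with four observations.

\smallskip
(a) If $\beta\in U_\V$ and $\sigma_\zeta\beta\in B$ for all $\zeta\neq\xi$, then $\sigma_\xi\beta\in B$. Indeed, the finite sum $\sum_\zeta\sigma_\zeta\beta$ lies in $B$.

(b) A residue $\partial_z\beta$ which lies in $U_{\V(z,\zeta)}$, in particular one in $W_{\V(z,\zeta)}$, does not contribute to $\sigma_\zeta\beta$. Let $\theta\in K_r(L)$. For a unit $u$ at $z$ we have $\partial_z\{u,\theta\}=\pm\{u(z),\partial_z\theta\}$. Hence $\sigma_\zeta\{u,\theta\}=0$ if $u\in1+\pi^{n+1}\O_\zeta$. For fixed $\theta$ the same holds for all $u$ close enough to $1$ at $\zeta$, since only finitely many $z$ matter.

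(c) Let $a_\zeta\in\O_\zeta$ be given for finitely many $\zeta$. By the Chinese remainder theorem there is an $a\in\O_\V$ which is regular and arbitrarily close to $a_\zeta$ at each of these $\zeta$, and which is a unit at each $v\notin\bigcup\V_\zeta$. If the $a_\zeta$ are prime to $\pi$ and the approximation is close enough, then $a\in\O_\V^\times$.

(d) Given $x\in L^\times$ and $\nu\geq1$, there is a $u\in1+\pi^\nu\O_\xi$ with $ux\in1+\pi^\nu\O_v$ for all $v\in\V\setminus\V_\xi$. To see this, let $R$ be the semi-local ring of $Y$ at $\xi$ and these $v$, and write $x=b/c$ with $b,c\in R$. We have $R/\pi^l=\O_\xi/\pi^l\times\prod_v\O_v/\pi^l$. For large $l$ choose $b',c'\in R$ with images $(1,b)$ and $(1,c)$, and put $u=c'/b'$.

\medskip
\emph{Step 1. Let $a,h,g_1,\dots,g_r\in\O_\xi$, with $a$ prime to $\pi$ and $g:=g_1\cdots g_r\neq0$. Put $f=1+\pi^\nu h/a$. Assume that}
\begin{enumerate}
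\item[(i)] \emph{$\nu=n$ and $g\in\O_\xi^\times$, or}
\item[(ii)] \emph{$\nu=n+1+s$ for some $s\geq0$ with $\pi^s\in(a,g)$.}
\end{enumerate}
\emph{Then $\beta=\{f,g_1,\dots,g_r\}$ satisfies $\sigma_\xi\beta\in B$.}

By (d) and (b) we may multiply $f$ by an element of $1+\pi^{\nu+1}\O_\xi$ and so assume that $f\in1+\pi^\nu\O_\V$. This changes $h$ but not $a$. Let $\Sigma$ be a finite set containing $\xi$ such that $f\in1+\pi^\nu\O_\zeta$ for $\zeta\notin\Sigma$. By (c) choose successively $g'_1,\dots,g'_r\in L^\times$, with $g'_i$ close to $g_i$ at $\xi$ and close to $1$ at the other points of $\Sigma$. In case (i) we also require that $g'_i\in\O_\V^\times$, and that $g'_i$ is a unit at every $\zeta$ at which an earlier $g'_l$ is not. Then $\beta'=\{f,g'_1,\dots,g'_r\}$ lies in $U_\V$; in case (ii) this follows from Lemma \ref{symbols}(1). By (a) it suffices to show that $\sigma_\zeta\beta'=0$ for $\zeta\neq\xi$ and that $\sigma_\xi\beta'=\sigma_\xi\beta$.

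Let $\zeta\notin\Sigma$. In case (ii) apply (b). In case (i) at most one $g'_i$ is not a unit at $\zeta$. So for $z$ through $\zeta$ the residue $\partial_z\beta'$ is a multiple of a symbol of units with an entry $f(z)$. It lies in $U_{\V(z,\zeta)}$.

Let $\zeta\in\Sigma\setminus\{\xi\}$. For $z$ through $\zeta$ we have $\partial_z\beta'=\ord_z(f)\{g'_1(z),\dots,g'_r(z)\}$. The finitely many $z$ with $\ord_z(f)\neq0$ do not depend on the $g'_i$. Since $r\geq1$, these residues lie in $W_{\V(z,\zeta)}$ if the approximation is close enough.

It remains to compare $\partial_z\beta$ and $\partial_z\beta'$ for $z$ through $\xi$. Put $a'=af=a+\pi^\nu h$ and $g'=g'_1\cdots g'_r$, and put $s=0$ in case (i). The ideal $(a,g)$ contains $a$ and $\pi^s$, hence a power of $\m_\xi$. By Nakayama's lemma $(a,g')=(a,g)$ for close approximations. Since $\nu>s$, we also have $\pi^s\in(a',g)$.

If $aa'$ vanishes on $z$, then $g$ therefore does not. The two residues are $\ord_z(f)\{g_1(z),\dots,g_r(z)\}$ and $\ord_z(f)\{g'_1(z),\dots,g'_r(z)\}$. For close approximations they agree modulo $W_{\V(z,\xi)}$.

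If $aa'$ does not vanish on $z$, then $\partial_z\beta=\pm\{f(z),\partial_z\{g_1,\dots,g_r\}\}$. This is zero unless $g$ vanishes on $z$. If it does, we are in case (ii) and $a(z)$ divides $\pi^s$ in $\O_{\V(z,\xi)}$. Then $f(z)\equiv1\bmod\pi^{n+1}$, so $\partial_z\beta\in W_{\V(z,\xi)}$. The same argument applies to $\beta'$. This completes Step 1.

\medskip
\emph{Step 2. Let $a\in\O_\xi$ be prime to $\pi$. Let $\theta=\{g_1,\dots,g_r\}$, where the $g_i\in L^\times$ are units at every $z$ through $\xi$ on which $a$ vanishes. Then $\sigma_\xi\{\tilde a/a,\theta\}\in B$ for all $\tilde a$ close enough to $a$ at $\xi$.}

By prime avoidance each $g_i$ is a quotient of elements of $\O_\xi$ which vanish on none of these $z$. So we may assume that $g_i\in\O_\xi$. Then $(a,g_1\cdots g_r)$ lies in no prime of height one and contains some $\pi^s$. Put $\nu=n+1+s$. The ideal $(a,\pi^\nu)$ contains a power of $\m_\xi$. So if $\tilde a$ is close to $a$, then $\tilde a=ua+\pi^\nu h$ with $h\in\O_\xi$ and $u$ close to $1$. Thus
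$$\tilde a/a=u\cdot\big(1+\pi^\nu h/(ua)\big).$$
Apply (b) to the first factor and Step 1(ii) to the second.

\medskip
\emph{Step 3. Let $f\in1+\pi^\nu\O_{\V_\xi}$ and $\theta=\{g_1,\dots,g_r\}$ with $g_2,\dots,g_r\in\O_{\V_\xi}^\times$. Assume that}
\begin{enumerate}
\item[(i)] \emph{$\nu=n$ and $g_1\in\O_{\V_\xi}^\times$, or}
\item[(ii)] \emph{$\nu=n+2$ and $g_1=\pi$.}
\end{enumerate}
\emph{Let $T$ be the set of $z$ through $\xi$ at which some $g_i$ is not a unit. If $f$ is a unit at all $z\in T$, then $\sigma_\xi\{f,\theta\}\in B$.}

By (d) and (b) we may assume that the entries of $\theta$ other than $\pi$ lie in $\O_\V^\times$. Let $\Sigma$ be a finite set containing $\xi$ outside which these entries are units. The function $(f-1)/\pi^\nu$ is regular at $\V_\xi$ and at $T$. By prime avoidance it equals $h/a$ with $a,h\in\O_\xi$, where $a$ is prime to $\pi$ and vanishes on no $z\in T$. The element $a'=af=a+\pi^\nu h$ has the same two properties.

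By (c) choose $\tilde a\in\O_\V^\times$ and $\tilde h\in\O_\V$ which are close to $a$ and $h$ at $\xi$, and close to $1$ and $0$ at the other points of $\Sigma$. Put $\tilde a'=\tilde a+\pi^\nu\tilde h$. Then $\tilde\beta=\{\tilde a'/\tilde a,\theta\}$ lies in $U_\V$. For $\zeta\in\Sigma\setminus\{\xi\}$ we have $\sigma_\zeta\tilde\beta=0$ by (b). For $\zeta\notin\Sigma$ we have $\sigma_\zeta\tilde\beta\in B$ by Step 1 applied at $\zeta$, with $s=1$ in case (ii). So $\sigma_\xi\tilde\beta\in B$ by (a). Finally
$$\tilde\beta-\{f,\theta\}=\{\tilde a'/a',\theta\}-\{\tilde a/a,\theta\},$$
and Step 2 applies to both terms on the right.

\medskip
\emph{Step 4: the general case.} Consider a generator $\{f,\theta\}$ of $U_{\V_\xi}$, with $f\in1+\pi^n\O_{\V_\xi}$, $\theta=\{g_1,\dots,g_r\}$ and $g_i\in\O_{\V_\xi}^\times$. Define $T$ as in Step 3. For $z\in T$ the approximation theorem for the Krull domain $\O_\xi$ gives an $h_z\in\O_{\V_\xi}^\times$ which has a simple pole at $z$, has no other pole on $\Spec\O_\xi$, and vanishes on the other members of $T$. Put
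$$f_z=1-\pi^{n+2}h_z.$$
Then $f\prod_{z\in T}f_z^{\ord_z(f)}$ lies in $1+\pi^n\O_{\V_\xi}$ and is a unit at all members of $T$. By Step 3(i) it therefore suffices to treat the symbols $\{f_z,\theta\}$.

Put $l_i=\ord_z(g_i)$ and $g_i^*=g_ih_z^{l_i}\in\O_{\V_\xi}^\times$. The Steinberg relation $\{f_z,\pi^{n+2}h_z\}=0$ gives
$$\{f_z,\theta\}=\{f_z,\ \pi^{(n+2)l_1}g_1^*,\ \dots,\ \pi^{(n+2)l_r}g_r^*\}.$$
Each $g_i^*$ is a unit at $z$, the only pole of $f_z$ through $\xi$. It is also a unit at each zero of $f_z$ through $\xi$, because such a zero is not in $T$ and $h_z$ is a unit there. Expanding the right-hand side and using $\{\pi,\pi\}=\{\pi,-1\}$, we obtain a combination of symbols covered by Step 3.
\end{proof}

We define an auxiliary subgroup $\Phi_n\subset\CH_1(X,K_j)$. For $j\geq1$ it is the image of $U_0(X)$. So it is generated by the push-forwards along maps $\Spec A'\to X$ of symbols $\{f,g_2,\dots,g_j\}$, where $A'$ is a discrete valuation ring finite over $A$, $f\in1+\pi^nA'$ and $g_i\in A'^\times$. For $j=0$ put
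$$\Phi_n=\sum_{\phi:Y\to X}\phi_*\ker[\Pic(Y)\to\Pic(Y_n)],$$
where $\phi$ runs through all $A$-morphisms from normal models of relative dimension one.

\begin{proposition}\label{inverse}
There is a homomorphism
$$\gamma_n:H^d(X_1,\K_{q,X_n})\to\CH_1(X,K_j)/\Phi_n$$
such that $\gamma_n\circ i_n^*=\rho$ modulo $\Phi_n$. In particular $\rho(\ker i_n^*)\subset\Phi_n$.
\end{proposition}

\begin{proof}
\emph{The quotient complex.} Consider the subgroup of $\bar C_m(X)$ generated by all $\phi_*\sigma_\xi(U_{\V_\xi})$, where $\phi:Y\to X$ is a finite morphism from a normal model of relative dimension $m+1$ and $\xi\in\Xi_m(Y)$. Let $N_m$ be its preimage in $C_m(X)$, and put $N_{-1}=0$. By Lemma \ref{grading}(1) we have
$$C_m(X)/N_m=\bigoplus_{\xi\in\Xi_m(X)}G_\xi,$$
with $G_\xi$ a quotient of $\bar C_\xi$.

A symbol of units has residue zero, so $\partial=\partial^h$ on each $U_m(X)$. By construction $N_m$ contains $U_m(X)+\partial U_{m+1}(X)$. By Key lemma \ref{key},
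$$N_m=U_m(X)+\partial U_{m+1}(X)\qquad\text{if }m+j\geq1.$$
In that case $\partial N_m=\partial U_m(X)\subset N_{m-1}$. If $m=j=0$, then $\partial N_0\subset M_0(X)=0$. So the groups $N_m\subset M_{m+1}(X)$ form a subcomplex. Let $\bar M$ be the quotient. Its terms are
$$\bar M_{m+1}=\bigoplus_{\xi\in\Xi_m(X)}G_\xi\ \oplus\bigoplus_{\xi\in\Xi_{m+1}(X)}K_{m+j}(k(\xi)),$$
so each summand is attached to a point of $X_1$.

\emph{The differential is local.} We claim that $\partial$ maps a summand attached to $\xi$ into the summands attached to points of $\overline{\{\xi\}}$. This needs proof only for $G_\xi$. Take a generator $\alpha$ as in Lemma \ref{grading}(3), and let $\phi:Y\to\overline{\{y\}}$ be the normalisation. The residue of $\alpha$ at each $v\in\V(y)\setminus\V(y,\xi)$ is zero. If $m\geq1$ and $\zeta\in\Xi_{m-1}(Y)$ satisfies $\phi(\zeta)\notin\overline{\{\xi\}}$, then no $v\in\V_\zeta$ has centre $\xi$. Hence $\alpha\in W_{\V_\zeta}\subset U_{\V_\zeta}$ by Lemma \ref{symbols}, and $\phi_*\sigma_\zeta\alpha$ vanishes modulo $N_{m-1}$. This proves the claim.

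For an open subset of $X$, divide $\bar M$ by the summands attached to points outside it. By the claim this defines a complex $\bar{\mathcal M}$ of flasque sheaves on $X$, supported on $X_1$. By Lemma \ref{grading}(2) the projection $M_*(X)\to\bar M$ induces a morphism $\mathcal M\to\bar{\mathcal M}$.

\emph{The map $\gamma_n$.} The first term of $\bar{\mathcal M}$ is $\bigoplus_\eta i_{\eta*}G_\eta$, where $\eta$ runs through the generic points of $X_1$. A map into this sheaf is determined by its stalks at the $\eta$. By (K1) and (K2), the kernel of the surjection $\K_{q,X}\to\K_{q,X_n}$ is generated at $\eta$ by symbols of units with an entry in $1+\pi^n\O_{X,\eta}$. These vanish in $G_\eta$ by Lemma \ref{grading}(2). Therefore the composite $\K_{q,X}\to\mathcal M\to\bar{\mathcal M}$ factors through a morphism of complexes $\K_{q,X_n}\to\bar{\mathcal M}$. Taking $H^d$ gives a map
$$H^d(X_1,\K_{q,X_n})\to H_1(\bar M)=\CH_1(X,K_j)/\mathrm{im}(N_0)$$
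which is compatible with $\rho$.

It remains to see that $\mathrm{im}(N_0)\subset\Phi_n$. For $j\geq1$ this holds because $N_0=U_0(X)+\partial U_1(X)$. For $j=0$ the group $N_0$ is generated by cycles $\phi_*\sigma_\xi(a'/a)$, where $Y$ has relative dimension one and $a,a'\in\O_{Y,\xi}$ are prime to $\pi$ and congruent modulo $\pi^n$. As $A$ is henselian, a horizontal prime divisor through $\xi$ has no other closed point. So $Z=\Spec\O_{Y,\xi}/(a)$ and $Z'=\Spec\O_{Y,\xi}/(a')$ are Cartier divisors on $Y$. They are flat over $A$, and $Z_n=Z'_n$. Hence $\sigma_\xi(a'/a)=[Z']-[Z]$ represents a line bundle which is trivial on $Y_n$.
\end{proof}

\section{Moving congruent pairs}\label{secmoving}

We now show that $\Phi_n\subset F_n(X)$. The image of a complete intersection under a morphism need not be a complete intersection, so we need a moving argument.

\begin{lemma}\label{projection}
Let $P$ be connected and regular, projective and flat over $A$ of relative dimension $d\geq1$. Let $\pr:P'=P\times\PP^1\to P$ be the projection. Then $\pr_*F_n(P')\subset F_n(P)$.
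\end{lemma}

\begin{proof}
Let $(Z,u)$ and $(Z',u')$ be a congruent pair on $P'$. We may assume that $Z$ and $Z'$ are local, with closed point $z$. Put $x=\pr(z)$. Let $s$ be the degree over $k(x)$ of the common fibre of $Z$ and $Z'$ over $x$. We use induction on $s$. If $s=1$, then $Z\to P$ and $Z'\to P$ are closed immersions by Nakayama's lemma, and we are done.

Let $s\geq2$. Choose a coordinate $t$ on $\PP^1$ which is finite at $z$, and write $\O(Z)=\O_{P,x}[t]/I$. Both $\O(Z)$ and $\O(Z')$ are generated by $1,t,\dots,t^{s-1}$ as $\O_{P,x}$-modules. So $I$ contains a monic polynomial $f_0$ of degree $s$. It cuts out the fibre of $Z$ in $\PP^1_{k(x)}$, so it is part of a minimal system of generators $f_0,\dots,f_d\in I$ of $I_z$. After division by $f_0$ we may assume that $\deg f_d<s$. Put $g_0=f_d$, and for $1\leq i\leq j$ let $g_i$ be a polynomial of degree $<s$ representing $u_i$.

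A section of $\O_{P'}(m,l)$ is a binary form of degree $l$ whose coefficients are forms of degree $m$ on $P$. Let $\Delta\subset P$ be defined by $(I\cap\O_{P,x})^2$; it is finite over $A$. We call a section a \emph{lift} of a polynomial if their coefficients agree on $\Delta$. The two then agree modulo $I^2$.

\emph{A relative curve through $Z$.} By Lemma \ref{forms}(1), $f_0$ has a lift $E_0$ with $l=s$ whose $s+1\geq3$ coefficients have a common zero set $\Gamma\subset P_1$ of dimension at most $d-3$. Note that $x\notin\Gamma$. Then $V(E_0)\cap P'_1$ has dimension at most $d$, and $\pr^{-1}(\Gamma)$ has dimension at most $d-2$. Apply Lemma \ref{forms}(1) on $P'$ to these two sets. We obtain forms $E_1,\dots,E_{d-1}$ with $E_i\equiv f_i\bmod I^2$ such that the special fibre of
$$S=V(E_0,\dots,E_{d-1})$$
has dimension one and does not meet $\pr^{-1}(\Gamma)$. Since $P'$ is regular, $S$ is flat over $A$ and $S_1$ is Cohen--Macaulay of pure dimension one. Every fibre of $S_1\to P_1$ has degree at most $s$, and the fibre over $x$ is supported at $z$.

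\emph{A symbol on $S$.} For $i=0,\dots,j$ we choose successively lifts $G_i$ of $g_i$ and $H_i$ of $1$, both sections of $\O_{P'}(m_i,s-1)$, with two properties.
\begin{enumerate}
\item They vanish at no generic point of $S_1$, and at no point of $S_1\setminus\{z\}$ at which an earlier $G_lH_l$ vanishes.
\item The coefficients of $G_i$ have no common zero on $\pr(S_1)\setminus\{x\}$, and neither do those of $H_i$.
\end{enumerate}
For (1) it suffices to avoid finitely many closed points of $S_1\setminus\{z\}$. Let $y\neq x$ be the image of one of them. The fibre of $S_1$ over $y$ has degree at most $s$, so some binary form of degree $s-1$ over $k(y)$ vanishes nowhere on it. Add these points $y$ to $\Delta$ and prescribe the coefficients there accordingly. Since there are $s\geq2$ coefficients, Lemma \ref{forms}(1) then gives (2) as well.

Consider the element
$$\omega=\sum_\eta\length(\O_{S,\eta})\,\{G_0/H_0,\dots,G_j/H_j\}\in M_2(P'),$$
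where $\eta$ runs through the generic points of $S$. Its entries are units at the generic points of $S_1$. The divisors $S\cap V(G_iH_i)$ are finite and flat over $A$ and pairwise disjoint. By \cite[Lem. 1.7.2]{Fu98} we get
\begin{equation}\label{boundary}
\partial\omega=\sum_{i=0}^j(-1)^i\big([S\cap V(G_i),w_i]-[S\cap V(H_i),w_i]\big),
\end{equation}
where $w_i$ is the tuple of the $G_l/H_l$ with $l\neq i$. The connected component of $(S\cap V(G_0),w_0)$ through $z$ is $(Z,u)$. The closed point of every other component in \eqref{boundary} lies over $\pr(S_1)\setminus\{x\}$. By (2) the fibre of such a component has degree at most $s-1$.

\emph{The congruent construction.} We may take all degrees on $P$ so large that Lemma \ref{forms}(2) applies to $Z'$. It gives $E'_i\equiv E_i$ and $G'_i\equiv G_i$ modulo $\pi^n$ such that the $E'_i$ and $G'_0$ vanish on $Z'$, and $G'_i=u'_iH_i$ on $Z'$ for $i\geq1$. With $S'=V(E'_0,\dots,E'_{d-1})$ and the functions $G'_i/H_i$ we get a second formula \eqref{boundary}, congruent to the first term by term. The component of $S'\cap V(G'_0)$ through $z$ contains $Z'$. Both are finite and flat over $A$ with the same reduction, so they are equal.

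Subtracting the two formulas writes $[Z,u]-[Z',u']$ as a combination of differences of congruent pairs with smaller $s$.
\end{proof}

\begin{proposition}\label{PhiF}
$\Phi_n\subset F_n(X)$.
\end{proposition}

\begin{proof}
For every morphism $\phi:Y\to X$ of projective $A$-schemes we have $\phi_*F_n(Y)\subset F_n(X)$. Indeed, for a congruent pair on $Y$ the scheme-theoretic union $Z\cup Z'$ is finite over $A$. It therefore has a closed immersion over $X$ into some $X\times(\PP^1)^N$, and we apply Lemma \ref{projection} $N$ times.

Let $j\geq1$ and $Y=\Spec A'$. A symbol $\{f,g_2,\dots,g_j\}$ as in the definition of $\Phi_n$ equals $[Y,(f,g_2,\dots,g_j)]-[Y,(1,g_2,\dots,g_j)]$. So it lies in $F_n(Y)$.

Let $j=0$, let $Y$ be a normal model of relative dimension one, and let $\mathcal L$ be a line bundle on $Y$ which is trivial on $Y_n$. The scheme $Y$ is Cohen--Macaulay and has only finitely many non-regular points, all closed. Choose a form $G$ of large degree $m$ which vanishes neither at these points nor at the generic points of $Y_1$. By Serre vanishing $G|_{Y_n}$ lifts to a section $G'$ of $\mathcal L(m)$. Then $V(G)$ and $V(G')$ are Cartier divisors in the regular locus, finite and flat over $A$, and they form a congruent pair. The class of $\mathcal L$ is $[V(G')]-[V(G)]\in F_n(Y)$.
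\end{proof}

\section{Main theorem}

\begin{theorem}\label{main}
The map $i_n^*:H^d(X,\K_{q,X})\to H^d(X_1,\K_{q,X_n})$ is surjective, and
$$\rho(\ker i_n^*)=\Phi_n=F_n(X).$$
If $X$ is smooth over $A$ or $\rho$ is bijective, then $i_n^*=res_{X_n}\circ\rho$ for a unique map $res_{X_n}$, and the sequence
$$0\to F_n(X)\to\CH_1(X,K_j)\xrightarrow{res_{X_n}}H^d(X_1,\K_{q,X_n})\to0$$
is exact.
\end{theorem}

\begin{proof}
Surjectivity follows from Proposition \ref{surj} and (K1). Propositions \ref{inverse} and \ref{PhiF} give $\rho(\ker i_n^*)\subset\Phi_n\subset F_n(X)$. It remains to show that $F_n(X)\subset\rho(\ker i_n^*)$.

Let $(Z,u)$ and $(Z',u')$ be a congruent pair of local schemes with closed point $x$. The ideal of $Z$ in $\O_{X,x}$ is generated by a regular sequence $f_1,\dots,f_d$. Choose $f'_i\equiv f_i\bmod\pi^n$ in the ideal of $Z'$. These elements generate it, by the flatness of $Z'$ and Nakayama's lemma. Lift $u_i$ and $u_i'$ to units $\tilde u_i\equiv\tilde u'_i\bmod\pi^n$ of $\O_{X,x}$.

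On a small neighbourhood $O$ of $x$ the function $f_i$ defines a class $[f_i]\in H^1_{V(f_i)}(O,\O^\times)$. Since $Z\subset O$, the cup product
$$c=[f_1]\cup\dots\cup[f_d]\cup\{\tilde u_1,\dots,\tilde u_j\}$$
lies in $H^d_Z(O,\K_q)=H^d_Z(X,\K_{q,X})$. Define $c'$ in the same way. The two sets of functions agree on $X_n$, so $c$ and $c'$ have the same image in $H^d(X_1,\K_{q,X_n})$.

The Gersten complexes of all weights form a module over $\K_*$. If $f$ is a non-zero-divisor on a Cohen--Macaulay subscheme $T$, then multiplication by $[f]$ takes the class of $[T]$ to that of $\pm\partial(\{f\}\cdot[T])=\pm[T\cap V(f)]$. Applying this $d$ times gives $\rho(c)=\pm[Z,u]$ and $\rho(c')=\pm[Z',u']$, with the same sign. So $[Z,u]-[Z',u']\in\rho(\ker i_n^*)$.

For the last assertion, $\rho$ is surjective and $i_n^*$ vanishes on $\ker\rho$, by Proposition \ref{resdefined} or by assumption. So $res_{X_n}$ exists and is unique, and its kernel is $\rho(\ker i_n^*)$.
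\end{proof}

\begin{proposition}\label{smoothgen}
Let $X$ be smooth over $A$ and let $j=0$. Then $F_n(X)$ is generated by the differences of congruent pairs which are \'etale over $A$. It is also the sum of the groups $\phi_*\ker[\Pic(C)\to\Pic(C_n)]$ for smooth projective relative curves $\phi:C\to X$.
\end{proposition}

\begin{proof}
We use the following form of Bertini's theorem. Let $\Delta\subset X$ be a local closed subscheme, finite over $A$, with closed point $x$, and let $s\leq d$. Then there are forms $E_1,\dots,E_s$ of arbitrarily large degrees, with prescribed restrictions to $\Delta$, such that $(V(E_1,\dots,E_s)\cap X_1)\setminus\{x\}$ is smooth over $k$ of dimension $d-s$. On $X_1$ this is classical for infinite $k$, and it is \cite[Thm. 1.2]{Po04} for finite $k$. One lifts the forms to $X$ and corrects them by Lemma \ref{forms}(2) with $n=1$.

Let $Z,Z'$ be a congruent pair of local schemes, and let $I=(f_1,\dots,f_d)$ be the ideal of $Z$. Choose such forms $E_1,\dots,E_d$ with $E_i\equiv f_i\bmod I^2$. Then choose $E'_i\equiv E_i\bmod\pi^n$ vanishing on $Z'$. As in the proof of Lemma \ref{projection},
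$$V(E_1,\dots,E_d)=Z\sqcup T,\qquad V(E'_1,\dots,E'_d)=Z'\sqcup T'.$$
Here $T$ and $T'$ are congruent and \'etale over $A$. The two complete intersections have the same class in $\CH_1(X)$, so $[Z]-[Z']=[T']-[T]$. This proves the first assertion.

Now let $Z,Z'$ be congruent, local and \'etale over $A$, with ideals $I,I'\subset\O_{X,x}$. If $I=(f_1,\dots,f_d)$, then $\pi,f_1,\dots,f_d$ is a regular system of parameters. Reorder so that $f_d$ has the least valuation in the discrete valuation ring $\O(Z')$. After subtracting multiples of $f_d$ we may assume that $f_1,\dots,f_{d-1}\in I\cap I'$. By Bertini's theorem choose $E_i\equiv f_i\bmod(I\cap I')^2$ for $i<d$, and put $C=V(E_1,\dots,E_{d-1})$. The curve $C_1$ is smooth away from $x$. It is regular at $x$ and $k(x)/k$ is separable, so it is smooth there too. Thus $C$ is a smooth projective relative curve containing $Z$ and $Z'$, and $\O_C(Z-Z')$ is trivial on $C_n$.

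Conversely, the groups attached to smooth curves lie in $\Phi_n=F_n(X)$.
\end{proof}

\begin{proposition}\label{divisible}
The group $F_n(X)$ is divisible by every prime which is invertible in $k$. If $A$ has mixed characteristic $(0,p)$ and $pA=\pi^eA$, then $pF_n(X)=F_{n+e}(X)$ for $n>e/(p-1)$.
\end{proposition}

\begin{proof}
In the first case let $\ell$ be the prime and put $n'=n$. In the second put $\ell=p$ and $n'=n+e$. In both cases the polynomial $((1+\pi^nt)^\ell-1)/(\ell\pi^n)$ lies in $t+\pi A[t]$. By Hensel's lemma the $\ell$-th power map
\begin{equation}\label{power}
1+\pi^nR\to1+\pi^{n'}R
\end{equation}
is bijective for every henselian local ring $R$ which is flat over $A$ and in which $\pi$ is not a unit. For $j\geq1$ this gives $\ell\Phi_n=\Phi_{n'}$ at once.

For $j=0$ let $Y$ be a normal model of relative dimension one, and let $\iota:Y_K\to Y$ be the inclusion. Consider the \'etale sheaf $\mathcal U_n=\ker(\O_Y^\times\to\O_{Y_n}^\times)$. The image of $H^1_{\text{\'et}}(Y,\mathcal U_n)$ in $\Pic(Y)$ is $\ker[\Pic(Y)\to\Pic(Y_n)]$. By \eqref{power} and the Kummer sequence on $Y_K$, the sequence
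$$0\to\iota_!\mu_\ell\to\mathcal U_n\xrightarrow{\ \ell\ }\mathcal U_{n'}\to0$$
is exact. The \'etale cohomology of $\iota_!\mu_\ell$ vanishes by proper base change. So $\ell$ induces an isomorphism on $H^1_{\text{\'et}}$, and again $\ell\Phi_n=\Phi_{n'}$. We conclude by Theorem \ref{main}.
\end{proof}

This completes the proofs of Theorems \ref{thmA} and \ref{thmB}.

\begin{corollary}\label{finitelevel}
Let $A$ have mixed characteristic $(0,p)$, with $pA=\pi^eA$, and let $r\geq1$. Then the pro-group $(F_n(X)/p^r)_n$ is zero. If $X$ is smooth over $A$ or $\rho$ is bijective, then
$$res_{X_n}:\CH_1(X,K_j)/p^r\to H^d(X_1,\K_{d+j,X_n}/p^r)$$
is bijective for every $n>re+e/(p-1)$.
\end{corollary}

\begin{proof}
For such $n$ we have $F_n(X)=p^rF_{n-re}(X)$. This gives the first assertion. The second follows from Theorem \ref{main}, since $H^d(X_1,-)$ is right exact.
\end{proof}

\begin{remark}
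For $A=W(k)$ with $p>2$ the bound reads $n\geq r+1$, and it cannot be lowered. Let $k$ be finite, let $j=0$, and let $X$ be an elliptic curve with supersingular reduction. By the formal logarithm, $\Pic(X)$ is the product of $\Z$, a finite group of order prime to $p$, and $pA$. The subgroup $F_r$ corresponds to $p^rA$, which is not contained in $p^r\cdot pA$.
\end{remark}

\section{Open problems}

The equality $\rho(\ker i_n^*)=F_n(X)$ holds for every regular $X$. However, if $A$ has mixed characteristic and $X$ is not smooth, we have not shown that $res_{X_n}$ exists. As in \cite[Sec. 10]{KEW16}, we then need Bloch's formula to define it. Krishna and Rathore \cite[Thm. 1.3]{KR26} prove this formula for $d=2$ and $j=0$ when the reduced special fibre has simple normal crossings.

\begin{quest}
Does Proposition \ref{resdefined} hold for every regular scheme which is projective and flat over $A$?
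\end{quest}

A positive answer would remove the additional hypothesis in the second half of Theorem \ref{thmB}, with no other change to the proof.

\end{document}
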